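# Infinitely generated relations on tensor space and the multilinear Specht problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every positive characteristic we construct quotient towers of the symmetric group algebras whose kernels are not finitely generated. Consequently the group ring of the finitary symmetric group over a nonzero commutative ring $\Bbbk$ satisfies the ascending chain condition on two-sided ideals if and only if $\Bbbk$ is a noetherian $\mathbb Q$-algebra. The same construction gives a negative solution to Specht's problem for multilinear identities in every positive characteristic, for associative algebras with or without $1$ and for Lie algebras.

## Introduction

A second fundamental theorem of invariant theory describes, in all degrees at once, the kernel of a map from a tower of diagram algebras to a tower of centralizer algebras. In the classical cases finitely many relations suffice: an antisymmetrizer for the general linear group, a Pfaffian for the symplectic group, and a few minors for the orthogonal group. Bowman, Enyang and Goodman [BEG] give a framework for quotient towers which yields these statements over the integers. This raises the question of how general the finiteness is. Does *every* quotient of the tower of symmetric group algebras have a finitely generated kernel?

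Equivalently, does the group algebra of $\mathfrak S_\infty=\bigcup_r\mathfrak S_r$ satisfy the ascending chain condition on two-sided ideals? In characteristic zero it does, by a theorem of Formanek and Lawrence [FL]. In odd characteristic the maximal ideals were classified by Baranov and Kleshchev [BaK], and Coulembier [Co] has related the ideals to symmetric tensor categories. Our first result answers the question over every ground ring.

**Theorem A.** *Let $\Bbbk$ be a field of characteristic $p>0$. There is an infinite sequence in $\Bbbk\mathfrak S_\infty$, no member of which lies in the two-sided ideal generated by the others. For a nonzero commutative ring $\Bbbk$, the ring $\Bbbk\mathfrak S_\infty$ satisfies the ascending chain condition on two-sided ideals if and only if $\Bbbk$ is a noetherian $\mathbb Q$-algebra.*

The failure already occurs among quotients of the classical centralizer algebras $\operatorname{End}_{\mathsf{GL}(V)}(V^{\otimes r})$ with $\dim V=2p^2+p+1$.

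By work of Razmyslov [R1] and Procesi [P], relations on tensor space are closely tied to polynomial identities. The corresponding finiteness question for identities is Specht's problem [Sp]. Kemer [Ke] proved that in characteristic zero every system of identities of associative algebras follows from a finite subsystem.

In positive characteristic, counterexamples were found by Belov [Be], Grishin [Gr] and Shchigolev [Sh], and earlier, for Lie algebras, by Vaughan-Lee [V] and Drensky [Dr]. These examples use identities with repeated variables, which in characteristic $p$ cannot be recovered from their linearizations. They do not decide whether Kemer's theorem survives for *multilinear* identities, that is, whether the associative operad is noetherian. To our knowledge this problem, like the question settled by Theorem A, has remained open.

**Theorem B.** *Let $\Bbbk$ be a field of characteristic $p>0$. There are multilinear Lie polynomials $\ell_2,\ell_3,\dots$ over $\mathbb F_p$ and unital associative $\Bbbk$-algebras $U_2,U_3,\dots$ such that $\ell_j$ is an identity of $U_m$ if and only if $j\ne m$.*

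Thus one system of multilinear identities is infinitely based for associative algebras, for unital associative algebras, and for Lie algebras.

The proof has two parts. We first find infinitely many independent relations among tensor products of exterior powers. They are indexed by cycles, and are detected by the connected part of $\det(x)^p$ divided by $p$. For $p=2$ this is a bipartite version of the cycle construction used by Ganapathy [Ga],  building on work of Draisma, Krasilnikov and Krone, to produce a non-noetherian $\mathsf{GL}$-algebra. We need such a construction for all $p$, and we need it to survive on a space $V$ of fixed finite dimension.

These relations do not live on tensor space, because $\Lambda^pV$ is not a summand of $V^{\otimes p}$. In the second part we move them there by applying a Frobenius twist and tensoring with a Steinberg module. The functor which undoes this operation is standard [J, II.10.5], [An]. We show that independence is preserved even after multiplying by a prescribed nonzero tensor. Taking this tensor from a Capelli polynomial, Razmyslov's method of absorbing traces [R2] turns the relations into ordinary polynomial identities.

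**Outline.** Section 1 collects the facts on tilting modules that we use. Section 2 proves a general transfer theorem, Theorem 2.5, and Section 3 constructs the family of cycles to which it applies. Theorems A and B are proved in Sections 4 and 5.

## 1. Tilting modules and tensor ideals

Fix a prime $p$ and write $\mathbb F=\mathbb F_p$. Put
$$n=2p^2+p+1.$$
Let $G=\mathsf{GL}_n$, regarded as a group scheme over $\mathbb F$, and let $V$ be its natural module. All $G$-modules are rational and finite dimensional. We write $L(\lambda)$, $\nabla(\lambda)$ and $T(\lambda)$ for the simple, induced and indecomposable tilting modules of highest weight $\lambda$.

### 1.1. Polynomial tilting modules

For a composition $\alpha$, put $\Lambda^\alpha V=\Lambda^{\alpha_1}V\otimes\Lambda^{\alpha_2}V\otimes\cdots$. Let $\mathcal T$ be the category of polynomial tilting modules. Its objects are the direct summands of finite direct sums of the $\Lambda^\alpha V$. We use the following known facts.

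**(T1)** The category $\mathcal T$ is closed under tensor products, and its indecomposable objects are the $T(\lambda)$ with $\lambda_1\ge\dots\ge\lambda_n\ge0$. If $\lambda$ is a maximal weight of $M\in\mathcal T$, then $T(\lambda)$ is a summand of $M$ [Do].

**(T2)** If $\lambda$ is a $p$-regular partition of $r$ with at most $n$ parts, then $T(\lambda)$ is a summand of $V^{\otimes r}$ [BrK, §4]. This applies in particular if the parts of $\lambda$ are distinct.

**(T3)** The place permutation action $\mathbb F\mathfrak S_r\to\operatorname{End}_G(V^{\otimes r})$ is surjective [DP].

**Definition 1.1.** A *tensor ideal* of $\mathcal T$ is a family of subspaces of its morphism spaces which is closed under composition and tensor product with arbitrary morphisms of $\mathcal T$. We write $\langle\Sigma\rangle$ for the tensor ideal generated by a set $\Sigma$.

Thus $\langle\Sigma\rangle$ is spanned by the morphisms $a\circ(f\otimes\mathrm{id}_{\Lambda^\gamma V})\circ b$ with $f\in\Sigma$. We say that $f'$ *factors through* $f$ if $f'=a\circ f\circ b$ for some $G$-maps $a,b$. Reordering tensor factors does not affect membership in a tensor ideal, and we do so without comment.

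### 1.2. Exterior powers and minors

An $N\times M$ matrix $x$ of indeterminates induces a map $\Lambda(x)$ from $\Lambda(V\otimes\mathbb F^M)$ to $\Lambda(V\otimes\mathbb F^N)$ with polynomial coefficients. We have
$$\Lambda(xy)=\Lambda(x)\Lambda(y),\qquad \Lambda(x\oplus y)=\Lambda(x)\otimes\Lambda(y).$$
Write
$$\Lambda(x)=\sum_A x^A\xi_A,\qquad x^A=\prod_{k,l}x_{kl}^{A_{kl}},$$
where $A$ runs over matrices of nonnegative integers.

If $A$ has column sums $\alpha$ and row sums $\beta$, then $\xi_A$ is a $G$-map $\Lambda^\alpha V\to\Lambda^\beta V$, extended by zero on the other summands. If $A$ is diagonal, then $\xi_A$ is the identity of $\Lambda^\alpha V$. Skew Howe duality [Do], [AR] gives:

**(T4)** The maps $\xi_A$ span $\operatorname{Hom}_G\big(\Lambda(V\otimes\mathbb F^M),\Lambda(V\otimes\mathbb F^N)\big)$.

Now take $M=N$. We need to recognize the matrix coefficients of $\Lambda(x)$.

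**Definition 1.2.** The *width* of a polynomial $F(x)$ is the degree in $\tau$ of $F(x+\tau uv^{\mathsf T})$, where $u,v$ are column vectors of indeterminates.

Width is subadditive on products, and a minor of $x$ has width at most $1$.

**Lemma 1.3.** *If $F\in\mathbb F[x]$ has width at most $n$, then there is a linear functional $\theta$ on $\operatorname{End}_{\mathbb F}\Lambda(V\otimes\mathbb F^N)$ with $\theta(\Lambda(x))=F(x)$.*

*Proof.* We have $\Lambda(V\otimes\mathbb F^N)\cong\Lambda(\mathbb F^N)^{\otimes n}$. So the matrix coefficients of $\Lambda(x)$ span the same space $P$ as the products of at most $n$ minors. Let $P'\supseteq P$ be the space of polynomials of width at most $n$. Both are $\mathsf{GL}_N\times\mathsf{GL}_N$-submodules of $\mathbb F[x]$. Specializing $u$ to a coordinate vector shows that elements of $P'$ have degree at most $n$ in each row of $x$.

By the straightening law [DEP], each homogeneous component of $\mathbb F[x]/P$ has a filtration with factors $\nabla(\lambda)\boxtimes\nabla(\lambda)$, where $\lambda_1>n$. Such a factor has socle $L(\lambda)\boxtimes L(\lambda)$. Hence every nonzero submodule of $\mathbb F[x]/P$ has a weight whose degree in some row exceeds $n$. It follows that $P'=P$. ∎

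## 2. A framework for transferring relations to tensor space

### 2.1. The Steinberg component

Fix an integer $d\ge1$ and a power $q=p^e>\max(p,d)$. Let $G_e$ be the $e$-th Frobenius kernel, and write $M^{[e]}$ for the $e$-th Frobenius twist of $M$. Put
$$\sigma_0=(q-1)(n-1,\dots,1,0),\qquad \sigma=\sigma_0+(d,\dots,d),$$
$$\mathrm{St}=L(\sigma_0),\qquad S=L(\sigma)=\mathrm{St}\otimes\det{}^{d}.$$
We use two properties of these Steinberg modules [J, II.3.18, II.10.2, II.E.9].

**(S1)** They are absolutely simple, projective and injective as $G_e$-modules.

**(S2)** For every dominant weight $\lambda$,
$$\mathrm{St}\otimes T(\lambda)^{[e]}\cong T(\sigma_0+q\lambda),\qquad S\otimes T(\lambda)^{[e]}\cong T(\sigma+q\lambda).$$

The group $G_e$ acts trivially on $\operatorname{Hom}_{G_e}(S,M)$. We may therefore define a functor $\Phi$ on $G$-modules by
$$\Phi(M)^{[e]}=\operatorname{Hom}_{G_e}(S,M).$$

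**Lemma 2.1.**

1. *The functor $\Phi$ is exact, $\Phi(S)=\mathbb F$, and $\Phi(M\otimes X^{[e]})\cong\Phi(M)\otimes X$ naturally in $M$ and $X$.*
2. *Evaluation $S\otimes\Phi(M)^{[e]}\to M$ is a naturally split injection.*
3. *The functor $\Phi$ maps $\mathcal T$ into $\mathcal T$.*

*Proof.* Part (1) follows from (S1) and the definition. By (S1), $S$ is the only simple module in its $G_e$-block, and this block is semisimple. Since $S$ extends to $G$, the decomposition of $M$ into this block and the sum of the others is $G$-stable. This gives (2).

For (3), let $M\in\mathcal T$, let $X$ be an indecomposable summand of $\Phi(M)$, and let $\lambda$ be a maximal weight of $X$. By (2), $S\otimes X^{[e]}$ belongs to $\mathcal T$. It has the same endomorphism ring as $X$, so it is indecomposable, and hence is $T(\sigma+q\lambda)$. Applying $\Phi$ and (S2) gives $X\cong T(\lambda)$. Finally, $d+q\lambda_n\ge0$ and $d<q$, so $\lambda_n\ge0$. ∎

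**Lemma 2.2.** *For every $t\ge0$, the module $S\otimes\big((\Lambda^pV)^{\otimes t}\big)^{[e]}$ is a summand of $S\otimes V^{\otimes pqt}$.*

*Proof.* Let $K$ be the kernel of $V^{\otimes p}\to\Lambda^pV$, and put $C=K\otimes(\Lambda^pV)^*$. By (S1), the obstruction to splitting $S\otimes V^{\otimes p}\to S\otimes\Lambda^pV$ lies in
$$\operatorname{Ext}^1_G(S,S\otimes C)\cong H^1\big(G,\Phi(S\otimes C)\big).$$
If $L(\lambda)$ is a composition factor of $\Phi(S\otimes C)$, then $\sigma+q\lambda$ is a weight of $S\otimes C$. Comparing degrees gives $\sum_i\lambda_i=0$, and comparing first coordinates gives $q\lambda_1\le p$. Since $q>p$, we obtain $\lambda=0$. The obstruction therefore vanishes, because $H^1(G,\mathbb F)=0$.

Thus $S\otimes\Lambda^pV$ is a summand of $S\otimes V^{\otimes p}$. Repeating this $q$ times shows that $S\otimes(\Lambda^pV)^{\otimes q}$ is a summand of $S\otimes V^{\otimes pq}$. By (T1) and (S2), it has in turn the summand
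$$T(\sigma+q(1^p))\cong S\otimes(\Lambda^pV)^{[e]}.$$
This proves the case $t=1$, and the general case follows by iteration. ∎

**Lemma 2.3.** *If $0\ne h\in\operatorname{End}_G(V^{\otimes d})$, then $\mathrm{id}_S$ factors through*
$$\eta=h\otimes\mathrm{id}_{V^{\otimes(n-1)d}}\otimes\mathrm{id}_{\mathrm{St}}.$$

*Proof.* Let $X$ be the image of $h$. The module $X^*\otimes\det^d$ is polynomial of degree $(n-1)d$, so each of its composition factors occurs in $V^{\otimes(n-1)d}$. Since $\det^d$ embeds in $X\otimes X^*\otimes\det^d$, it is a composition factor of $X\otimes V^{\otimes(n-1)d}$. Hence $S$ is a composition factor of the image of $\eta$, and exactness gives $\Phi(\eta)\neq0$.

The modules $V^{\otimes nd}\otimes\mathrm{St}$ and $S$ have the same degree. By Lemma 2.1(3), $\Phi(V^{\otimes nd}\otimes\mathrm{St})$ is polynomial of degree zero, so $G$ acts on it trivially. Therefore $\mathrm{id}_{\mathbb F}$ factors through $\Phi(\eta)$. Now apply Lemma 2.1(2). ∎

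### 2.2. The transfer theorem

**Definition 2.4.** Let $(W_m)$ be a family of endomorphisms of homogeneous modules $X_m\in\mathcal T$. It is *stably independent* if, for all $m$ and all $t\ge0$,
$$W_m\otimes\mathrm{id}_{(\Lambda^pV)^{\otimes t}}\notin\langle W_j: j\ne m\rangle.$$

**Theorem 2.5.** *Let $(W_m)$ be stably independent, and let $0\neq h\in\operatorname{End}_G(V^{\otimes d})$ with $d\ge1$. There are integers $r_m$ and elements $z_m\in\operatorname{End}_G(V^{\otimes r_m})$ such that, for all $m$ and all $s\ge0$,*
$$h\otimes z_m\otimes\mathrm{id}_{V^{\otimes s}}\notin\langle z_j:j\ne m\rangle.$$

*Proof.* Choose $q$ as in Section 2.1. Put $I_m=\langle W_j:j\ne m\rangle$, and let $J_m$ consist of those morphisms $f$ of $\mathcal T$ for which
$$\Phi(f\otimes\mathrm{id}_T)\in I_m\quad\text{for all }T\in\mathcal T.$$
By Lemma 2.1(3), this defines a tensor ideal. Put $Z_j=\mathrm{id}_{\mathrm{St}}\otimes W_j^{[e]}$, which is a morphism of $\mathcal T$ by (S2). Since
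$$\Phi(Z_j\otimes\mathrm{id}_T)\cong\mathrm{id}_{\Phi(\mathrm{St}\otimes T)}\otimes W_j,$$
we have $Z_j\in J_m$ for $j\ne m$.

We claim that
$$h\otimes Z_m\otimes\mathrm{id}_{V^{\otimes s}}\notin J_m\qquad\text{for all }s\ge0.\tag{2.1}$$
Suppose otherwise. Increasing $s$, we may assume that $s=(n-1)d+pqt$. The morphism in (2.1) is then $\eta\otimes\mathrm{id}_{V^{\otimes pqt}}\otimes W_m^{[e]}$. By Lemmas 2.3 and 2.2, the morphism
$$\mathrm{id}_S\otimes\big(\mathrm{id}_{(\Lambda^pV)^{\otimes t}}\otimes W_m\big)^{[e]}$$
factors through it, and so belongs to $J_m$. Applying $\Phi$ contradicts stable independence. This proves (2.1).

Let $r_m$ be the degree of $\mathrm{St}\otimes X_m^{[e]}$. The indecomposable summands of this module have highest weights $\sigma_0+q\lambda$, which have distinct parts. By (T2), its identity is a finite sum $\sum_i\pi_i\iota_i$ of maps through $V^{\otimes r_m}$. The finitely many endomorphisms $\iota_iZ_m\pi_k$ of $V^{\otimes r_m}$ generate the same tensor ideal as $Z_m$.

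At least one of them satisfies (2.1) in place of $Z_m$. Otherwise each would fail for all large $s$, and then so would $Z_m$. Choose such an endomorphism as $z_m$. Since $\langle z_j:j\ne m\rangle\subseteq J_m$, the theorem follows. ∎

## 3. An independent family of cycles

### 3.1. The connected part of a power of the determinant

In this subsection we work over $\mathbb Z$. Let $m\ge2$, let $x$ be an $m\times m$ matrix of indeterminates, and write
$$\det(x)^p=\sum_Ac_Ax^A.$$
Each $A$ in this sum has all row and column sums equal to $p$. We regard $A$ as a bipartite multigraph whose vertices are the rows and columns.

Write $A!=\prod A_{kl}!$ and $\partial^A=\prod(\partial/\partial x_{kl})^{A_{kl}}$. The integer $A!\,c_A=\partial^A\det(x)^p$ is a derivative of a $p$-th power, so it is divisible by $p$. Up to sign, it is the product of the corresponding integers for the connected components of $A$. Hence
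$$A!\,c_A\equiv0\pmod{p^2}\qquad\text{if }A\text{ is disconnected}.\tag{3.1}$$
If $A$ is connected, then all its entries are less than $p$, so $p$ divides $c_A$. We may therefore define
$$\omega_m=\frac1p\sum_{A\text{ connected}}c_Ax^A\in\mathbb Z[x].$$

Let $B_m=(p-1)1_m+C_m$, where $1_m$ is the identity matrix and $C_m$ is the permutation matrix of an $m$-cycle. Its graph is a cycle of length $2m$ with edge multiplicities alternately $p-1$ and $1$. Only two monomials of $\det(x)$ are supported on this cycle, so
$$c_{B_m}=\pm p.\tag{3.2}$$
In particular, $x^{B_m}$ has coefficient $\pm1$ in $\omega_m$.

**Lemma 3.1.** *For every $m$, the reduction of $\omega_m$ modulo $p$ has width at most $2p^2$.*

*Proof.* Let $\pi$ be a set partition of the $2m$ vertices, with $|\pi|$ blocks. Form $x_\pi$ from $x$ by setting $x_{kl}=0$ whenever row $k$ and column $l$ lie in different blocks. Then $\det(x_\pi)^p$ is the sum of the terms $c_Ax^A$ for which the partition into components of $A$ refines $\pi$. Möbius inversion in the lattice of set partitions gives
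$$p\,\omega_m=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\,\det(x_\pi)^p.$$

If $|\pi|>2p$, the coefficient is divisible by $p^2$. If $|\pi|\le2p$, then $\det(x_\pi)$ is zero or, up to sign, a product of at most $2p$ minors. Its $p$-th power then has width at most $2p^2$. So for $i>2p^2$, the coefficient of $\tau^i$ in $p\,\omega_m(x+\tau uv^{\mathsf T})$ is divisible by $p^2$. ∎

For a polynomial $F$ in an $N\times N$ matrix $x$ and for $j\ge2$, define
$$\Theta_jF=\partial_y^{B_j}F(x+gyg')\big|_{y=0}.$$
Here $g$, $y$ and $g'$ are matrices of indeterminates of sizes $N\times j$, $j\times j$ and $j\times N$. By the chain rule, $\Theta_j$ is a homogeneous polynomial of degree $pj$ in the derivations $\partial/\partial x_{kl}$, with coefficients in $\mathbb Z[g,g']$.

**Lemma 3.2.** *If $j\ne m$, then $\Theta_j\omega_m\equiv0\pmod p$.*

*Proof.* For $j>m$ this holds by degree, so assume $j<m$.

The polynomial $\det(x+gyg')$ has degree at most one in each row of $y$. By the Cauchy–Binet formula, its component of degree $j$ in $y$ is $\det(y)\,D$ for some $D\in\mathbb Z[x,g,g']$. The component of degree $pj$ of its $p$-th power is therefore $\det(y)^pD^p$. By (3.2),
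$$\Theta_j\det(x)^p=\pm p\,B_j!\,D^p.$$
Let $E$ be any exponent matrix with entries summing to $p(m-j)$. This sum is positive, so $\partial^E(D^p)\equiv0\pmod p$. Thus
$$\partial^E\Theta_j\det(x)^p\equiv0\pmod{p^2}.$$

On the other hand, $\partial^E\Theta_j$ is a $\mathbb Z[g,g']$-linear combination of operators $\partial^A$ of order $pm$. By (3.1), the disconnected monomials contribute nothing modulo $p^2$, so
$$\partial^E\Theta_j\det(x)^p\equiv p\,\partial^E\Theta_j\omega_m\pmod{p^2}.$$
Hence $\partial^E\Theta_j\omega_m\equiv0\pmod p$ for every such $E$.

The polynomial $\Theta_j\omega_m$ is homogeneous of degree $p(m-j)$ in $x$. Like $\omega_m$, it has degree less than $p$ in each $x_{kl}$. So each of its coefficients is, up to a unit modulo $p$, one of the derivatives just shown to vanish. ∎

### 3.2. Stable independence

For $m\ge2$, define
$$W_m=\xi_{B_m}\in\operatorname{End}_G\big((\Lambda^pV)^{\otimes m}\big).$$

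**Theorem 3.3.** *The family $(W_m)_{m\ge2}$ is stably independent.*

*Proof.* Fix $m$ and $t$, and put $N=m+t$. Let $x'$ and $x''$ be the diagonal blocks, of sizes $m$ and $t$, of an $N\times N$ matrix $x$. Put
$$F(x)=\omega_m(x')\det(x'')^p\in\mathbb F[x].$$
By Lemma 3.1, $F$ has width at most $2p^2+p\le n$. Lemma 1.3 provides a functional $\theta$ with $\theta(\Lambda(x))=F(x)$. In other words, $\theta(\xi_A)$ is the coefficient of $x^A$ in $F$. By (3.2),
$$\theta\big(W_m\otimes\mathrm{id}_{(\Lambda^pV)^{\otimes t}}\big)=\theta(\xi_{B_m\oplus p1_t})=\pm1.$$

It remains to show that, for $j\ne m$, the functional $\theta$ vanishes on every endomorphism $a\circ(W_j\otimes\mathrm{id}_{\Lambda^\gamma V})\circ b$ of $\Lambda(V\otimes\mathbb F^N)$. Take matrices of indeterminates of suitable sizes, with $y$ of size $j\times j$, and consider
$$\Lambda\begin{pmatrix}g&k\end{pmatrix}\,\Lambda(y\oplus z)\,\Lambda\begin{pmatrix}g'\\k'\end{pmatrix}=\Lambda(gyg'+kzk').$$
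By (T4), the endomorphism in question is a linear combination of coefficients of this expression at monomials whose $y$-part is $y^{B_j}$. So it suffices to show that $y^{B_j}$ has coefficient zero in $F(gyg'+kzk')$.

That coefficient is $(B_j!)^{-1}\Theta_jF$ evaluated at $x=kzk'$. Derivations annihilate $p$-th powers, so
$$\Theta_jF=\det(x'')^p\,\Theta_j\big(\omega_m(x')\big).$$
This is zero by Lemma 3.2. ∎

**Remark 3.4.** On a space of dimension $p$, the map $\xi_{B_m}$ is multiplication by $c_{B_m}=\pm p$, which is zero. So each $W_m$ is a relation for $\mathsf{GL}_p$ in characteristic $p$. Theorem 3.3 shows that none of these relations follows from the others.

## 4. Quotients of the symmetric group algebras

Let $\Bbbk$ be a field of characteristic $p$. Let $K_n\subset\Bbbk\mathfrak S_\infty$ be the union of the kernels of the actions of $\Bbbk\mathfrak S_r$ on $(\Bbbk^n)^{\otimes r}$.

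**Theorem 4.1.** *There are elements $\tilde z_2,\tilde z_3,\dots$ of $\mathbb F\mathfrak S_\infty$ such that no $\tilde z_m$ lies in the ideal of $\Bbbk\mathfrak S_\infty$ generated by $K_n$ and the $\tilde z_j$ with $j\ne m$.*

*Proof.* Ideal membership is unaffected by extending the field, so we may take $\Bbbk=\mathbb F$. Apply Theorem 2.5 to the family of Theorem 3.3, with $h=\mathrm{id}_V$. By (T3), each $z_m$ lifts to some $\tilde z_m\in\mathbb F\mathfrak S_{r_m}$.

An expression for $\tilde z_m$ as a member of the stated ideal would hold in $\mathbb F\mathfrak S_r$ for some $r>r_m$. Letting it act on $V^{\otimes r}$ would give
$$z_m\otimes\mathrm{id}_{V^{\otimes(r-r_m)}}\in\langle z_j:j\ne m\rangle,$$
contrary to Theorem 2.5. ∎

**Corollary 4.2.** *The tower $\big(\operatorname{End}_{\mathsf{GL}_n}((\Bbbk^n)^{\otimes r})\big)_{r\ge0}$ has at least continuum many quotient towers whose kernels in $\Bbbk\mathfrak S_\infty$ are not finitely generated.*

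*Proof.* For an infinite subset $E\subseteq\{2,3,\dots\}$, let $I_E$ be the ideal generated by $K_n$ and the $\tilde z_j$ with $j\in E$. By Theorem 4.1, these ideals are distinct and none is finitely generated. The algebras $\Bbbk\mathfrak S_r/(I_E\cap\Bbbk\mathfrak S_r)$ form the required towers. ∎

*Proof of Theorem A.* The first assertion is contained in Theorem 4.1. Now let $\Bbbk$ be a nonzero commutative ring, and suppose that $\Bbbk\mathfrak S_\infty$ satisfies the ascending chain condition. Its quotient $\Bbbk$ is then noetherian. If some prime $p$ were not invertible, $\Bbbk$ would have a residue field of characteristic $p$, contradicting Theorem 4.1. So $\Bbbk$ is a $\mathbb Q$-algebra.

The converse is the Young diagram argument of [FL], with coefficients. Let $\Bbbk$ be a noetherian $\mathbb Q$-algebra, and let $e_\lambda\in\mathbb Q\mathfrak S_{|\lambda|}$ be the primitive central idempotent labelled by $\lambda$. An ideal $I$ is determined by the ideals
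$$I(\lambda)=\{c\in\Bbbk:ce_\lambda\in I\}.$$
By the branching rule, $I(\lambda)\subseteq I(\mu)$ whenever $\lambda\subseteq\mu$.

Given a chain $I_1\subsetneq I_2\subsetneq\cdots$, choose partitions $\lambda^i$ with $I_i(\lambda^i)\subsetneq I_{i+1}(\lambda^i)$. By Higman's lemma [H], an infinite subsequence of the $\lambda^i$ is weakly increasing under inclusion. For indices $i<j$ in this subsequence,
$$I_{i+1}(\lambda^i)\subseteq I_j(\lambda^j)\subsetneq I_{j+1}(\lambda^j).$$
This gives an infinite strictly ascending chain of ideals of $\Bbbk$, a contradiction. ∎

## 5. Multilinear identities

We work in the free associative algebra without $1$ over $\mathbb F$. A *T-ideal* is an ideal stable under all substitutions. Write $M_n=\operatorname{End}_{\mathbb F}(V)$. Polynomials which are multiplied together below are always taken in disjoint sets of variables.

### 5.1. Identities as relations on tensor space

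We recall the correspondence of Razmyslov [R1] and Procesi [P]. For a multilinear polynomial $f(a_1,\dots,a_r)$, define $f^\sharp\in\operatorname{End}_G(V^{\otimes(r+1)})$ by
$$\operatorname{tr}\big(f^\sharp\circ(a_0\otimes\cdots\otimes a_r)\big)=\operatorname{tr}\big(a_0f(a_1,\dots,a_r)\big)\qquad(a_i\in M_n).$$
Then $f^\sharp=0$ if and only if $f$ is an identity of $M_n$.

**Lemma 5.1.** *If a multilinear polynomial $f$ lies in the T-ideal generated by multilinear polynomials $f_i$, then $f^\sharp\in\langle f_i^\sharp\rangle$.*

*Proof.* The multilinear part of this T-ideal is spanned by polynomials obtained from the $f_i$ by repeating three operations: renaming variables, replacing a variable by a product of two variables, and multiplying on one side by a new variable.

The first operation conjugates $f^\sharp$ by a permutation. Up to renaming, the second composes $f^\sharp\otimes\mathrm{id}_V$ with a transposition. This follows from the formula $\operatorname{tr}(s\circ(a\otimes a'))=\operatorname{tr}(aa')$, where $s$ is the flip of $V\otimes V$. The third operation is the second applied to $a_0$. All three therefore preserve membership in a tensor ideal. ∎

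Put $\nu=n^2$, and let
$$\operatorname{Cap}(x,y)=\sum_{\pi\in\mathfrak S_\nu}\operatorname{sgn}(\pi)\,y_0x_{\pi(1)}y_1\cdots x_{\pi(\nu)}y_\nu$$
be the Capelli polynomial. It is not an identity of $M_n$. Indeed, take the $x_i$ to be the $\nu$ matrix units, and choose matrix units $y_i$ so that only the identity permutation contributes.

The following lemma is Razmyslov's absorption of traces [R2].

**Lemma 5.2.** *For every $z\in\operatorname{End}_G(V^{\otimes r})$ there is a multilinear polynomial $f(x,y,a_1,\dots,a_r)$ which agrees on $M_n$ with*
$$\operatorname{Cap}(x,y)\,\operatorname{tr}\big(z\circ(a_1\otimes\cdots\otimes a_r)\big).$$

*Proof.* By (T3), the second factor is a linear combination of products of traces of words in the $a_i$. Left multiplication by a matrix $w$ has trace $n\operatorname{tr}(w)$ on $M_n$. So every multilinear function $\varphi$ on $M_n$ which is alternating in $x_1,\dots,x_\nu$ satisfies
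$$\sum_{i=1}^{\nu}\varphi(x_1,\dots,wx_i,\dots,x_\nu)=n\operatorname{tr}(w)\,\varphi(x_1,\dots,x_\nu).$$
The right side is again alternating in the $x_i$, and $n\equiv1\pmod p$. Starting with $\varphi=\operatorname{Cap}$, we can therefore absorb the traces one at a time. ∎

### 5.2. An auxiliary Lie polynomial

For an associative algebra $\mathcal A$, let $R(\mathcal A)$ be the algebra of matrices $\begin{pmatrix}a&b\\0&0\end{pmatrix}$ over $\mathcal A$. We write its elements as pairs $(a,b)$. Then
$$(a,b)(a',b')=(aa',ab'),\qquad[(a,b),(0,b')]=(0,ab').\tag{5.1}$$
Define the multilinear Lie polynomial
$$v=\sum_{\pi\in\mathfrak S_{\nu+1}}\operatorname{sgn}(\pi)\,(\operatorname{ad}y_0)(\operatorname{ad}x_{\pi(1)})(\operatorname{ad}y_1)\cdots(\operatorname{ad}x_{\pi(\nu)})(\operatorname{ad}y_\nu)(\operatorname{ad}y_*)\,x_{\pi(\nu+1)}.$$
Let $v'$ be the sum of those terms in the associative expansion of $v$ which end in $x_{\nu+1}$.

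**Lemma 5.3.**

1. *If $\mathcal A$ satisfies the multilinear identities of $M_n$, then all values of $v$ on $R(\mathcal A)$ lie in $(0,\mathcal A)$.*
2. *Substituting $(0,x_{\nu+1})$ for $x_{\nu+1}$, and $(w,0)$ for each other variable $w$, sends $v$ to $(0,v')$.*
3. *The polynomial $v'$ is not an identity of $M_n$.*

*Proof.* Since $v$ alternates in $n^2+1$ variables, it is an identity of $M_n$. Projection to the first coordinate is a homomorphism, so (1) follows. Part (2) is immediate from (5.1).

For (3), make the substitution in (2) with $\mathcal A=M_n$ and $y_*=1$. The operator $\operatorname{ad}(1,0)$ annihilates each $(a,0)$ and fixes each $(0,b)$. So only the permutations fixing $\nu+1$ contribute, and $v'$ specializes to $\operatorname{Cap}(x,y)\,x_{\nu+1}$. ∎

### 5.3. The independent system

Put $H=\operatorname{Cap}\cdot\,v'$. Neither factor is an identity of $M_n$, and $\operatorname{Cap}$ ends in a free variable. Since $M_n$ is a prime ring, $H$ is not an identity of $M_n$.

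Apply Theorem 2.5 to the family of Theorem 3.3, now with $h=H^\sharp$, to obtain elements $z_m$ for $m\ge2$. Let $f_m$ be the polynomial which Lemma 5.2 associates with $z_m$.

**Theorem 5.4.** *Let $\Gamma_m$ be the T-ideal generated by the $f_j$ with $j\ne m$ together with all multilinear identities of $M_n$. Then $f_mv'\notin\Gamma_m$. In particular, $f_m\notin\Gamma_m$.*

*Proof.* Up to the order of the tensor factors,
$$f_j^\sharp=\operatorname{Cap}^\sharp\otimes z_j,\qquad(f_mv')^\sharp=H^\sharp\otimes z_m.$$
If $f_mv'\in\Gamma_m$, then Lemma 5.1 gives $H^\sharp\otimes z_m\in\langle z_j:j\ne m\rangle$. This contradicts Theorem 2.5. ∎

This already settles the problem for associative algebras without $1$. We now obtain all three cases together.

*Proof of Theorem B.* Whether a multilinear identity holds is unaffected by extending the field, so we may take $\Bbbk=\mathbb F$. Write $f_m=f_m(w_1,\dots,w_k)$, and define the multilinear Lie polynomial
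$$\ell_m=f_m(\operatorname{ad}w_1,\dots,\operatorname{ad}w_k)(v).$$
Let $\mathcal A_m$ be the quotient of the free algebra on countably many variables by $\Gamma_m$. Let $U_m$ be obtained from $R(\mathcal A_m)$ by adjoining a unit. The unit is central, so $\ell_j$ is an identity of $U_m$ if and only if it is an identity of $R(\mathcal A_m)$.

Evaluate $\ell_j$ in $R(\mathcal A_m)$, with $w_i=(a_i,b_i)$. By Lemma 5.3(1), the value of $v$ has the form $(0,b)$. By (5.1), the value of $\ell_j$ is
$$\big(0,\ f_j(a_1,a_2,\dots)\,b\big).$$
For $j\ne m$ this vanishes, because $f_j\in\Gamma_m$.

For $j=m$, take the $a_i$ to be free generators, and evaluate $v$ as in Lemma 5.3(2) on further free generators. The result is $(0,f_mv')$, which is nonzero by Theorem 5.4. ∎

**Corollary 5.5.** *Over every field of positive characteristic, the operads of associative algebras, of unital associative algebras and of Lie algebras each have at least continuum many ideals which are not finitely generated.*

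*Proof.* For an infinite subset $E\subseteq\{2,3,\dots\}$, take the ideal generated by the $\ell_j$ with $j\in E$. Regard each $U_m$ as an algebra over the operad in question. By Theorem B, these ideals are distinct and none is finitely generated. ∎
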